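# Strategyproof $k$-Facility Location in Every Metric Space, with a Ratio Depending Only on $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lu, Sun, Wang and Zhu (2010) asked whether a randomized strategyproof mechanism without money can approximate the optimal social cost of $k\ge3$ facilities within a factor independent of the number of agents. This was recently achieved for three facilities on the real line, by two mechanisms that are both manipulable for every $k\ge4$. We answer the question affirmatively for every $k$ and every metric space. Our mechanism opens at most $k$ facilities, lets every agent use her nearest one, is strategyproof in expectation, and has approximation ratio $k^{O(k)}$. It remains strategyproof when each agent's cost is her own private concave function of distance. A simpler version of the method gives a strategyproof $3$-approximation for facility location with uniform opening costs in every metric space.

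## 1. Introduction

There are $n$ agents with private locations $x_1,\dots,x_n$ in a metric space $(X,d)$. A randomized *$k$-facility mechanism* maps the reported locations to a random nonempty set $F\subseteq X$ with $|F|\le k$. Agent $i$ has cost $d(x_i,F)$, her distance to the nearest facility.

The mechanism is *strategyproof* (in expectation) if no agent can lower her expected cost by misreporting, whatever the others report. It has *approximation ratio* $\alpha$ if, on every truthful profile,
$$
\mathbb E\sum_i d(x_i,F)\le\alpha\cdot\mathrm{OPT}_k,
\qquad
\mathrm{OPT}_k=\inf_{1\le|O|\le k}\ \sum_i d(x_i,O).
$$
This is the basic problem of approximate mechanism design without money [13]; see [2] for a survey.

### Previous results

Randomization is necessary for a ratio independent of $n$. Already on the line, deterministic strategyproof mechanisms have ratio $\Omega(n)$ for $k=2$ [10], and anonymous ones have unbounded ratio for $k\ge3$ [6]. The best randomized guarantees known to us are as follows.

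| Facilities | Space | Ratio | Source |
|---|---|---|---|
| $k=2$ | any metric | $4$ | Lu, Sun, Wang, Zhu [10] |
| $k=2$ | Ptolemaic | $11/3$ | Ma, Peng [11] |
| $k=2$ | line | $\approx3.519$ | Jia [8] |
| $k=3$ | line | $6$ | Jia [8]; ratio $8$ by Aziz, Mackenzie, Suzuki [1] |
| $k\ge4$ | line | $n$ | Fotakis, Tzamos [7] |
| $k\ge3$ | $\mathbb R^2$, or any metric | none independent of $n$ | |

The mechanisms of [1] and [8] are defined for all $k$ on the line, and both papers prove that their mechanism is manipulable for every $k\ge4$.

For general $k$, ratios independent of $n$ were known in restricted or modified models. One is the case $n=k+1$ [4, 7]. Another is the *winner-imposing* model, where an agent whose report is selected is forced to use that facility. There the ratio $4k$ is achievable [5].

Lu et al. [10] asked for a constant ratio with three or more facilities. Fotakis and Tzamos [7] asked whether even $o(n)$ is possible for all $k\ge3$. Jia [8] asked for a ratio independent of $n$ for $k\ge4$ on the line, and for a ratio depending only on $k$ and the dimension in Euclidean space.

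### New results

We answer all of these questions.

**Theorem 1.** *For every $k\ge2$ and every metric space, there is a randomized $k$-facility mechanism that is strategyproof in expectation and has approximation ratio at most $16k^2(64k)^k$.*

*Moreover, truthful reporting minimizes $\mathbb E\,\varphi(d(x_i,F))$ simultaneously for every nondecreasing concave $\varphi$ with $\varphi(0)=0$.*

The mechanism is anonymous and opens facilities only at reported locations. It uses only the distances between reports, and can be run with $n^{O(k)}$ arithmetic operations.

Suppose the agents share a known increasing concave cost function $\varphi$ with $\varphi(0)=0$, as in [7]. Then $\varphi\circ d$ is a metric, so Theorem 1 gives the same ratio for the objective $\sum_i\varphi(d(x_i,F))$.

The point of Theorem 1 is that the ratio depends on neither $n$ nor the space. It does not improve the small constants known for $k=2$, or for $k=3$ on the line.

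Our second result concerns the variant in which any number of facilities may be opened, at cost $\gamma>0$ each. The objective is $\gamma|F|+\sum_i d(x_i,F)$, and agent $i$ still pays only $d(x_i,F)$. For this variant, Fotakis and Tzamos [5] gave a winner-imposing $8$-approximation, and a deterministic non-imposing $O(\log n)$-approximation on the line.

**Theorem 2.** *In every metric space, facility location with uniform opening costs has a non-imposing mechanism that is strategyproof in expectation and has approximation ratio at most $3$.*

### The approach

Each agent receives a random arrival time. She gets a facility if her distance from the earlier arrivals is large compared with her arrival time, where "large" is measured by a price. With a fixed price this gives Theorem 2.

For Theorem 1, the price must depend on the reports so that at most $k$ facilities open. Agents can then try to manipulate the price. We define it as a maximum over packings of balls, so an additional arrival can only raise it. An agent can therefore never cause a facility to open at someone else's report. She can cause facilities to close, and she might lie to avoid closing one that she likes. The radii in the packings are chosen so that such a lie costs at least as much as it gains.

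Several ingredients have precedents. Opening with probability proportional to distance appears in Meyerson's algorithm [12] and in the Proportional mechanism [10]. The rule in Section 3 is the Johnson–Mehl growth model [9]. Raising a threshold when a packing is found is reminiscent of the doubling algorithm for incremental clustering [3]. All proofs below are self-contained.

## 2. Arrival times and a criterion for strategyproofness

An *arrival* $p$ is a location in $X$ together with a time $t_p>0$. Distances between arrivals are distances between their locations. A *configuration* $\Pi$ is a finite nonempty set of arrivals with distinct times. We write
$$\Pi_u=\{p\in\Pi:t_p\le u\},$$
and $\Pi+(x,t)$ for $\Pi$ with one more arrival, at location $x$ and time $t$.

An *opening rule* selects a nonempty set $F(\Pi)\subseteq\Pi$ of *open* arrivals from each configuration. It defines a mechanism: give the reports independent exponential times of mean $1$, and place facilities at the open arrivals.

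To study incentives, fix the configuration $\Pi$ of the other agents, a true location $x$, and a report $x'$. (A lone agent always gets a facility at her report.) Let
$$
c(t)=d\bigl(x,F(\Pi+(x,t))\bigr),\qquad c'(t)=d\bigl(x,F(\Pi+(x',t))\bigr)
$$
be the agent's truthful and deviating costs when her own time is $t$. We ignore the finitely many $t$ that are arrival times in $\Pi$. For our rules, the outcome is decided by finitely many comparisons of rational functions of $t$, so $c$ and $c'$ are piecewise constant. Write $s_+=\max\{s,0\}$.

**Lemma 3.** *Suppose that for all $\Pi,x,x'$ there are $\delta\ge0$ and $\tau\in(0,\infty]$ such that $c(t)=0$ for $t<\tau$, $c'(t)\ge\delta$ for all $t$, and, if $\tau<\infty$,*
$$
\int_\tau^\infty\bigl(c(t)-c'(t)\bigr)_+\,dt\le\delta\tau. \tag{1}
$$
*Then truthful reporting minimizes $\mathbb E\,\varphi(d(x,F))$ for every nondecreasing concave $\varphi$ with $\varphi(0)=0$.*

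*Proof.* Condition on $\Pi$. If $\tau=\infty$ or $\delta=0$, then $c\le c'$ almost everywhere and we are done. Otherwise, concavity and $c'\ge\delta$ give
$$\varphi(c)-\varphi(c')\le\frac{\varphi(\delta)}{\delta}\,(c-c')_+ .$$
Since $e^{-t}$ is decreasing,
$$
\int_0^\infty e^{-t}\bigl(\varphi(c')-\varphi(c)\bigr)\,dt
\ \ge\ e^{-\tau}\,\tau\varphi(\delta)-e^{-\tau}\,\frac{\varphi(\delta)}{\delta}\,\delta\tau=0 .
$$
Now average over $\Pi$. ∎

In words, a lie loses at least $\delta\tau$ over the early arrival times, and (1) says that it cannot recover more over the later ones.

## 3. Opening costs: proof of Theorem 2

This section illustrates the method and is not used later.

Let $\lambda=2\gamma$. Say that $z$ *dominates* $p\ne z$ if $t_z+d(z,p)/\lambda\le t_p$. Open the undominated arrivals.

Domination is transitive, and only an earlier arrival can dominate a later one. Hence every closed arrival is dominated by an open one. It follows that the minimum
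$$
\tau_\Pi(x)=\min_{z\in\Pi}\bigl(t_z+d(x,z)/\lambda\bigr)
$$
is attained at an open arrival, so
$$
d(x,F(\Pi))\le\lambda\,\tau_\Pi(x). \tag{2}
$$

**Strategyproofness.** Fix $\Pi,x,x'$. Put $\tau=\tau_\Pi(x)$, $V=d(x,F(\Pi))$ and $\delta=\min\{d(x,x'),V\}$.

Adding an arrival never opens another one, so $c'\ge\delta$. Adding a dominated arrival changes nothing, by transitivity. Thus $c(t)=0$ for $t<\tau$ and $c(t)=V$ for $t>\tau$.

If $\delta=V$, then (1) is trivial. Otherwise $\tau_\Pi(x')\le\tau+\delta/\lambda$, so $c'(t)=V$ for $t>\tau+\delta/\lambda$. The integral in (1) is then at most $V\delta/\lambda$, which is at most $\delta\tau$ by (2). Lemma 3 applies.

**Cost.** Now let $\Pi$ contain all the agents. Let $\tau_i$ be the value of $\tau_\Pi(x_i)$ computed without agent $i$ (infinite if $n=1$), and let $\sigma_i=\tau_\Pi(x_i)=\min\{t_i,\tau_i\}$.

Given the other agents' times, agent $i$ is open with probability $1-e^{-\tau_i}$. This is also the conditional expectation of $\sigma_i$. By (2), the expected objective is therefore at most $(\gamma+\lambda)\sum_i\mathbb E\sigma_i$.

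Take any solution $O$ with connection cost $S$. Consider one of its clusters $C$, with $m$ agents and connection cost $S_C$. The first arrival $z$ of $C$ is a uniformly random member of $C$, and $\mathbb E\,t_z=1/m$. Using $\sigma_i\le t_z+d(x_i,z)/\lambda$ and the triangle inequality through the center of $C$, we get
$$\sum_{i\in C}\mathbb E\sigma_i\le1+2S_C/\lambda .$$
So the expected objective is at most $3\gamma(|O|+S/\gamma)=3(\gamma|O|+S)$. ∎

## 4. The $k$-facility mechanism

From now on, fix $k\ge2$ and put
$$K=64k .$$

**Packings.** Let $\lambda,u>0$. A *$(\lambda,u)$-packing* in $\Pi$ is a list of $k$ arrivals of $\Pi$, divided into *early members* $e_1,\dots,e_j$ and *late members* $\ell_1,\dots,\ell_{k-j}$ for some $0\le j\le k$, with two properties.

1. Every early member lies in $\Pi_u$. There is no condition on the times of late members.
2. Give the members the radii
$$
r(e_a)=\lambda K^{-a}\,t_{e_a},\qquad r(\ell_b)=\lambda K^{b}\,t_{\ell_b}.
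$$
Then any two entries $p,q$ of the list satisfy $d(p,q)\ge r(p)+r(q)$.

The radii are positive, so the members have distinct locations.

**Prices.** The *price* $\Lambda_\Pi(u)$ is the largest $\lambda$ for which $\Pi$ has a $(\lambda,u)$-packing, or $0$ if there is none. The maximum exists because there are finitely many lists and $k\ge2$. A $(\lambda,u)$-packing exists for every $0<\lambda\le\Lambda_\Pi(u)$.

**Opening rule.** An arrival $p\in\Pi$ is *blocked at $u$* if $u<t_p$, $\Pi_u\neq\emptyset$, and
$$
d(p,\Pi_u)\le\Lambda_\Pi(u)\,(4t_p-u). \tag{3}
$$
Let $F(\Pi)$ be the set of arrivals that are not blocked at any $u$.

> **Mechanism.** Give the reports independent exponential times of mean $1$, forming a configuration $\Pi$. Open facilities at $F(\Pi)$.

Three facts follow directly from the definitions.

- **(F1)** The price $\Lambda_\Pi(u)$ is nondecreasing in $u$, and it does not decrease when arrivals are added to $\Pi$.
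- **(F2)** The first arrival is open. An arrival blocked at $u$ is also blocked at the last arrival time that is at most $u$. So it suffices to test (3) at arrival times.
- **(F3)** Adding an arrival never opens another one: $F(\Pi+p)\subseteq F(\Pi)\cup\{p\}$. Indeed, the left side of (3) can only fall and the right side can only rise.

By (F2), the rule can be evaluated by enumerating at most $(k+1)n^k$ lists at each of the $n$ arrival times. We omit the subscript of $\Lambda$ when the configuration is $\Pi$.

## 5. Structure of the opening rule

Everything in this section is deterministic.

**Lemma 4 (feasibility).** *For every configuration, $|F(\Pi)|\le k$.*

*Proof.* Suppose $y_0,\dots,y_k$ are open, with times $t_0<\dots<t_k$. For $i\ge1$, let $u_i$ be the last arrival time in $\Pi$ before $t_i$, and put $s_i=d(y_i,\Pi_{u_i})/t_i$. Since $y_i$ is not blocked at $u_i$, we have $s_i>3\Lambda(u_i)\ge0$.

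Choose $j\in\{1,\dots,k\}$ minimizing $s_jK^{-j}$, and put $\lambda=s_j/2$. Form a list with early members $e_a=y_{j-a}$ for $1\le a\le j$ and late members $\ell_b=y_{j+b}$ for $1\le b\le k-j$. The early members lie in $\Pi_{u_j}$.

The radius of $y_i$ is $r_i=\lambda K^{i-j}t_i$, which increases with $i$. For $i<i'$,
$$
d(y_i,y_{i'})\ge s_{i'}t_{i'}\ge s_jK^{i'-j}t_{i'}=2r_{i'}\ge r_i+r_{i'} .
$$
So the list is a $(\lambda,u_j)$-packing, and $\Lambda(u_j)\ge s_j/2$. This contradicts $s_j>3\Lambda(u_j)\ge 0$. ∎

**Lemma 5 (exchange).** *Let $z$ be a late member of a $(\lambda,u)$-packing. Suppose $y\in\Pi_u$ satisfies $d(y,z)+\lambda t_y/K\le r(z)$. Then deleting $z$ and inserting $y$ as the first early member gives another $(\lambda,u)$-packing.*

*Proof.* The indices of the old early members rise by one, and the indices of the remaining late members do not rise. So none of their radii increases. The radius of $y$ is $\lambda t_y/K$. For every remaining member $q$, with its old radius $r(q)$,
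$$
d(y,q)\ge r(z)+r(q)-d(y,z)\ge\lambda t_y/K+r(q). \qquad ∎
$$

It follows that an arrival can raise an earlier price only from far away.

**Lemma 6.** *Let $\Pi^+=\Pi+p$ have prices $\Lambda^+$. Let $u<t_p$ with $\Pi_u\ne\emptyset$.*

*(a) If $\Lambda^+(u)>\Lambda(u)$, then $p$ is a late member of every $(\Lambda^+(u),u)$-packing in $\Pi^+$, and*
$$d(p,\Pi_u)>(K-1)\Lambda^+(u)\,t_p .$$

*(b) The arrival $p$ is blocked at $u$ in $\Pi^+$ if and only if $d(p,\Pi_u)\le\Lambda(u)(4t_p-u)$. In that case $\Lambda^+(u)=\Lambda(u)$.*

*Proof.* (a) Put $\lambda=\Lambda^+(u)$. A $(\lambda,u)$-packing in $\Pi^+$ must contain $p$, because $\lambda>\Lambda(u)$. Since $t_p>u$, the member $p$ is late, so $r(p)\ge K\lambda t_p$. If some $y\in\Pi_u$ had $d(y,p)\le(K-1)\lambda t_p$, Lemma 5 would replace $p$ by $y$. This would give a $(\lambda,u)$-packing in $\Pi$, which is impossible.

(b) Note that $\Pi^+_u=\Pi_u$. If $p$ is blocked at $u$, then $d(p,\Pi_u)\le4\Lambda^+(u)t_p$. By (a), $\Lambda^+(u)=\Lambda(u)$, and the stated inequality follows. The converse follows from (F1). ∎

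An arrival may be blocked because it is near an arrival that is itself closed. The next lemma shows that chains of this kind never lead far from an open facility. Write $F=F(\Pi)$, and define
$$
h(z)=d(z,F\cap\Pi_{t_z}),\qquad H(u)=\max_{z\in\Pi_u}\frac{h(z)}{t_z}.
$$
Thus $h(z)$ is the distance from $z$ to the nearest open arrival that is no later than $z$.

**Lemma 7 (covering).** *For every $u$ with $\Pi_u\ne\emptyset$:*

*(a) $H(u)\le\Lambda(u)/2$. In particular,*
$$
d(z,F\cap\Pi_u)\le\Lambda(u)\,u/2\qquad\text{for all }z\in\Pi_u. \tag{4}
$$

*(b) If $H(u)>0$, then $\Pi$ contains $k+1$ arrivals, any two of which satisfy*
$$d(p,q)\ge\frac{H(u)}{16K^k}\,(t_p+t_q).$$

*Proof.* Both $H$ and $\Lambda$ change only at arrival times, so we use induction over the arrival times $u$. If $H(u)=0$ there is nothing to prove, and this includes the first arrival time. If $H(u)$ equals its value at the preceding arrival time, both claims follow from the induction hypothesis and (F1).

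In the remaining case, the arrival $f$ at time $u$ has $h(f)=H(u)\,u>0$. Put
$$\mu=H(u)/8,\qquad G=F\cap\Pi_u,$$
so that $d(f,G)=8\mu u$. We will find a $(\mu,u)$-packing whose members are all far from $f$.

*Step 1: a packing whose early members are close to $G$.* Suppose $z\in\Pi_u$ is blocked at an arrival time $v$. Then $v<t_z\le u$, so the induction hypothesis gives
$$
h(z)\le d(z,\Pi_v)+\Lambda(v)v/2\le\Lambda(v)(4t_z-v)+\Lambda(v)v/2\le4\Lambda(v)\,t_z. \tag{5}
$$
Since $h(f)>0$, the arrival $f$ is blocked at some arrival time $v<u$, and (5) gives $\Lambda(v)\ge2\mu$. Hence there is a first arrival time $u_0<u$ with $\Lambda(u_0)\ge\mu$.

Call $z\in\Pi_u$ *served* if $d(z,G)\le4\mu u$. Every $z\in\Pi_{u_0}$ is served: either it is open, or it is blocked at an arrival time $v<u_0$, where $\Lambda(v)<\mu$ and (5) applies. So a $(\mu,u_0)$-packing is a $(\mu,u)$-packing whose early members are all served.

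Among all $(\mu,u)$-packings whose early members are served, fix one with the fewest late members.

*Step 2: every member $q$ of this packing satisfies*
$$
d(f,q)\ge\tfrac12\bigl(r(q)+\mu u\bigr). \tag{6}
$$
If $q$ is early, then $r(q)\le\mu u$ and $d(f,q)\ge d(f,G)-d(q,G)\ge4\mu u$. This gives (6).

Now let $q$ be late. Arrivals in $G$ are served, so Lemma 5 and the choice of packing imply
$$
d(y,q)>r(q)-\mu t_y/K\qquad\text{for all }y\in G. \tag{7}
$$
Suppose $t_q\le u$. By the definition of $H(u)$, some $y\in G$ has $t_y\le t_q$ and $d(y,q)\le8\mu t_q$. This contradicts (7), since $r(q)\ge K\mu t_q$.

Hence $t_q>u$, and $r(q)\ge K\mu u\ge19\mu u$. Apply (7) to the $y\in G$ nearest to $f$:
$$
d(f,q)\ge d(y,q)-8\mu u\ge r(q)-9\mu u\ge\tfrac12\bigl(r(q)+\mu u\bigr).
$$
This proves (6).

*Step 3: conclusion.* Every member has $r(q)\ge\mu K^{-k}t_q$. By (6), the $k$ members together with $f$ therefore satisfy (b).

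For (a), delete $\ell_1$ if there is a late member, and delete $e_k$ otherwise. Insert $f$ as the first early member, and replace $\mu$ by $K\mu/2$. Each remaining early index rises by one, and each remaining late index falls by one. So each remaining member has exactly half its old radius, while $f$ has radius $\mu u/2$.

By (6), the new list is a $(K\mu/2,u)$-packing. Therefore
$$\Lambda(u)\ge K\mu/2=KH(u)/16\ge2H(u). \qquad ∎$$

## 6. Strategyproofness

We verify the hypotheses of Lemma 3. Fix $\Pi$, $x$ and $x'$. Throughout this section, $\Lambda$ and $F$ refer to $\Pi$, the configuration without the agent. Put
$$
F_t=F(\Pi+(x,t)),\qquad F'_t=F(\Pi+(x',t)),
$$
$$
V=d(x,F),\qquad\delta=\min\{d(x,x'),V\}.
$$
By (F3), $c'(t)\ge\delta$ for all $t$.

### Step 0. We may assume $d(x,x')=\delta$

Suppose $d(x,x')>V$, so that $c'\ge\delta=V$. Let $y\in F$ be nearest to $x$, and let $x''$ be its location. We claim that reporting $x''$ produces a facility at $x''$ for every time $t$.

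If $t<t_y$, then every $u<t$ with $\Pi_u\neq\emptyset$ satisfies
$$d(x'',\Pi_u)>\Lambda(u)(4t_y-u)\ge\Lambda(u)(4t-u).$$
So $(x'',t)$ is open by Lemma 6(b).

If $t>t_y$, a packing containing $(x'',t)$ does not contain $y$. It remains a packing when $(x'',t)$ is replaced by $y$, which has the same location and a smaller time. So no price changes, and $y$ stays open.

Thus reporting $x''$ always costs at most $V\le c'(t)$. Replacing $x'$ by $x''$ leaves $\delta$ unchanged and can only increase the left side of (1). The value $\tau$ defined next does not depend on the report. We may therefore assume $d(x,x')=\delta$.

### Step 1. The threshold $\tau$

Let $\tau$ be the infimum of the times $t$ for which some arrival time $u<t$ of $\Pi$ satisfies
$$d(x,\Pi_u)\le\Lambda(u)(4t-u).$$
By (F2) and Lemma 6(b), the arrival $(x,t)$ is open for $t<\tau$. So $c(t)=0$ for those $t$.

It remains to prove (1) when $\tau<\infty$. There are finitely many arrival times, so one of them, $w\le\tau$, satisfies
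$$
d(x,\Pi_w)\le\lambda(4\tau-w),\qquad\text{where }\lambda:=\Lambda(w). \tag{8}
$$
For $t>\tau$, Lemma 6(b) shows that $(x,t)$ is blocked at $w$ and that the price at $w$ in $\Pi+(x,t)$ is still $\lambda$. Applying (4) in that configuration gives
$$
c(t)\le d(x,\Pi_w)+\lambda w/2\le D:=4\lambda\tau-\lambda w/2\qquad(t>\tau). \tag{9}
$$
If $D\le\delta$, then $c\le c'$ and (1) holds. So assume $\delta<D$. Then $\lambda>0$, and we may define
$$
\theta=\frac{\delta}{4\lambda\tau}\in[0,1),\qquad\tau'=\frac{\tau}{1-\theta}.
$$

### Step 2. Times between $\tau$ and $\tau'$

By (9) and $c'\ge\delta$,
$$
\begin{aligned}
\int_\tau^{\tau'}(c-c')_+\,dt
&\le(\tau'-\tau)(D-\delta)\\
&=\frac{\tau\theta}{1-\theta}\Bigl(4\lambda\tau(1-\theta)-\frac{\lambda w}{2}\Bigr)
\ \le\ \delta\tau-\frac{\delta w}{8}.
\end{aligned} \tag{10}
$$
The remaining steps show that the times after $\tau'$ contribute at most $\delta w/8$.

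### Step 3. After $\tau'$, a lie helps only by keeping a facility of $\Pi_w$ open

Let $t>\tau'$. Then
$$
\delta=4\theta(1-\theta)\lambda\tau'\le\lambda t
\qquad\text{and}\qquad
4\lambda t>4\lambda\tau(1+\theta)=4\lambda\tau+\delta. \tag{11}
$$
By (8) and (11), $d(x',\Pi_w)\le\lambda(4t-w)$. So $(x',t)$ is blocked, and $F'_t\subseteq F$ by (F3).

**Claim.** *If $t>\tau'$ and $c'(t)<c(t)$, then any $y\in F'_t$ nearest to $x$ has $t_y\le w$.*

*Proof.* We have $y\in F\setminus F_t$ and $d(x,y)<D<4\lambda t$. We exclude the two other ranges of $t_y$.

*Case 1: $t_y>t$.* Let $\lambda'$ be the price at time $t$ in $\Pi+(x',t)$. By (F1), $\lambda'\ge\lambda$, so $\delta\le\lambda't$ by (11). In that configuration $y$ is not blocked at $t$, so
$$d(y,x')>\lambda'(4t_y-t)>3\lambda't .$$
Hence $d(x,y)>2\lambda't$. But by (4), some member of $F'_t$ is within $\lambda't/2$ of $x'$, and so within $3\lambda't/2$ of $x$. This contradicts the choice of $y$.

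*Case 2: $w<t_y<t$.* In $\Pi+(x,t)$, the arrival $y$ is blocked at some $u<t_y$. Let $\lambda^+$ be the price at $u$ in that configuration. Since $u<t$, the set of arrivals up to time $u$ is still $\Pi_u$. Thus
$$d(y,\Pi_u)\le4\lambda^+t_y ,$$
and $\lambda^+>\Lambda(u)$ because $y$ is open in $\Pi$. By Lemma 6(a),
$$
d(x,y)\ge d(x,\Pi_u)-d(y,\Pi_u)>(K-5)\lambda^+t .
$$
If $u\ge w$, then $\lambda^+\ge\lambda$ by (F1). If $u<w$, we use that $y$ is not blocked at $w$ in $\Pi$:
$$
4\lambda^+t_y\ge d(y,\Pi_u)\ge d(y,\Pi_w)>\lambda(4t_y-w)>3\lambda t_y .
$$
Either way $\lambda^+\ge3\lambda/4$. Therefore $d(x,y)>\frac34(K-5)\lambda t>4\lambda t$, a contradiction. ∎

### Step 4. The gain from keeping one facility open

Let $Z$ be the set $F\cap\Pi_w$ with the first arrival of $\Pi$ removed. By Lemma 4, $|Z|\le k$. For $z\in Z$, let $g(z)$ be the distance from $z$ to the nearest earlier arrival of $\Pi$. Since $z$ is open, $g(z)>0$. Define
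$$
E_z=\{t>\tau':\ z\in F'_t\setminus F_t\},
$$
the set of times at which the lie keeps $z$ open and the truth does not. We show that
$$
\bigl(c(t)-c'(t)\bigr)_+\le\sum_{z\in Z}2g(z)\,\mathbf 1[t\in E_z]\qquad(t>\tau'). \tag{12}
$$

First, every $z\in Z\cap F'_t$ has an earlier member of $F'_t$ within distance $2g(z)$. To see this, let $u$ be the last arrival time before $t_z$, and let $\lambda'$ be the price at $u$ in $\Pi+(x',t)$. Since $t_z\le w<t$ and $z$ is open in that configuration,
$$g(z)=d(z,\Pi_u)>3\lambda't_z .$$
By (4), $d(z,F'_t\cap\Pi_u)\le g(z)+\lambda'u/2\le2g(z)$.

Now suppose $c'(t)<c(t)$. Start at a member of $F'_t$ nearest to $x$, which lies in $\Pi_w$ by the Claim. While the current arrival $z$ is not in $F_t$, move to an earlier member of $F'_t$ within distance $2g(z)$.

The first arrival of $\Pi$ belongs to $F_t$. So every arrival $z$ that we leave lies in $Z$ and has $t\in E_z$. Times decrease along the walk, so it visits no arrival twice and ends in $F_t$. The triangle inequality gives (12).

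### Step 5. Each set $E_z$ is short

Let $t'<t$ both belong to $E_z$. In $\Pi+(x,t)$, the arrival $z$ is blocked at some $u<t_z\le w$. Let $\lambda^+$ be the price at $u$ in that configuration. Then
$$
g(z)\le d(z,\Pi_u)\le\lambda^+(4t_z-u)\le4\lambda^+w. \tag{13}
$$
Since $z\in F$, we have $\lambda^+>\Lambda(u)$. By Lemma 6(a), there is a $(\lambda^+,u)$-packing in which $(x,t)$ is a late member, with radius $\lambda^+K^bt$ for some $b\ge1$.

Suppose $\lambda^+K(t-t')\ge\delta$. Replace $(x,t)$ by $(x',t')$ in this packing. The member moves by $\delta$, and its radius falls by at least $\delta$. So the result is a $(\lambda^+,u)$-packing in $\Pi+(x',t')$. By the middle inequality of (13), $z$ is then blocked at $u$ in $\Pi+(x',t')$. This contradicts $t'\in E_z$.

Therefore
$$
t-t'<\frac{\delta}{K\lambda^+}\le\frac{4\delta w}{K\,g(z)} .
$$
So $E_z$ has measure at most $4\delta w/(Kg(z))$. Integrating (12) gives
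$$
\int_{\tau'}^\infty(c-c')_+\,dt\le\sum_{z\in Z}2g(z)\cdot\frac{4\delta w}{K\,g(z)}\le\frac{8k\,\delta w}{K}=\frac{\delta w}{8}. \tag{14}
$$

Adding (10) and (14) proves (1). By Lemma 3, both incentive statements of Theorem 1 hold. ∎

## 7. The social cost

Let $\Pi$ be the random configuration of all $n$ truthful agents, and let $F=F(\Pi)$. We identify each agent with her arrival.

Fix any nonempty set $O$ of at most $k$ centers. Assign each agent to a nearest center, and discard unused centers. Center $o_i$ has a cluster $C_i$ of $m_i\ge1$ agents. Put
$$
\rho_z=d(z,O),\qquad S=\sum_z\rho_z,\qquad M=\max_z\frac{\rho_z}{t_z},\qquad A=16K^k .
$$

**A deterministic bound.** Among any $k+1$ arrivals, some two $p,q$ share a cluster. These satisfy $d(p,q)\le\rho_p+\rho_q\le M(t_p+t_q)$. Lemma 7(b) therefore gives $H(u)\le AM$ for all $u$. That is,
$$
h(z)\le AM\,t_z\qquad\text{for every agent }z. \tag{15}
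$$

Let $y_i$ be the first arrival of $C_i$ and let $T_i$ be its time. Put
$$R_i=\max\{\rho_z:t_z\le T_i\},$$
and note that $R_i\le MT_i$.

By (15), some open arrival $f$ has $t_f\le T_i$ and $d(y_i,f)\le AMT_i$. Let $C_j$ be the cluster of $f$. Both $\rho_{y_i}$ and $\rho_f$ are at most $R_i$, so
$$
d(o_i,o_j)\le(A+2)MT_i
\qquad\text{and}\qquad
d(o_i,F)\le d(o_i,o_j)+R_i .
$$
Consequently,
$$
d(o_i,F)\le R_i+\sum_{j\ne i}d(o_i,o_j)\,\mathbf 1\bigl[(A+2)MT_i\ge d(o_i,o_j)\bigr]. \tag{16}
$$

**A probability estimate.** For every agent $z$ and every $\alpha\ge0$,
$$
\Pr[t_z\le\alpha T_i]\le\alpha/m_i. \tag{17}
$$
There are three cases.

- If $z\notin C_i$, then $T_i$ is exponential with rate $m_i$ and independent of $t_z$. The probability is $\alpha/(\alpha+m_i)$.
- If $z\in C_i$ and $\alpha<1$, the probability is $0$.
- If $z\in C_i$ and $\alpha\ge1$, the event says that $t_z\le\alpha t_y$ for each of the other $m_i-1$ agents $y\in C_i$. Its probability is $\alpha/(\alpha+m_i-1)\le\alpha/m_i$.

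From (17) we obtain, for every $s>0$,
$$
\mathbb E R_i\le\sum_z\rho_z\Pr[t_z\le T_i]\le\frac{S}{m_i},
\qquad
\Pr[MT_i\ge s]\le\sum_z\Pr\Bigl[t_z\le\frac{\rho_z}{s}T_i\Bigr]\le\frac{S}{m_i\,s}.
$$

**Summing up.** Taking expectations in (16) gives
$$m_i\,\mathbb E\,d(o_i,F)\le S+(k-1)(A+2)S .$$
Hence
$$
\begin{aligned}
\mathbb E\sum_zd(z,F)
&\le S+\sum_im_i\,\mathbb E\,d(o_i,F)\\
&\le\bigl(1+k+k(k-1)(A+2)\bigr)S\ \le\ k^2A\,S .
\end{aligned}
$$
The last step uses $1+k+2k(k-1)\le2k^2\le kA$.

Taking the infimum over $O$ bounds the approximation ratio by $k^2A=16k^2(64k)^k$. Together with Lemma 4 and Section 6, this proves Theorem 1. ∎

## 8. Open questions

Theorem 1 shows that the loss due to strategyproofness is bounded by a function of $k$ alone. It does not determine that function.

Our exponential bound comes from the geometric radii in the packings. They make the price jump when an arrival is poorly served (Lemma 7), and they limit an agent's influence on earlier arrivals (Step 5). We do not know whether a ratio polynomial in $k$, or independent of $k$, is achievable, even on the line. Theorem 2 shows that an absolute constant is achievable when the hard budget is replaced by an opening cost.

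Our incentive guarantees concern deviations by a single agent. We also leave open whether a group-strategyproof mechanism can have a ratio independent of $n$.

## References

[1] H. Aziz, S. Mackenzie, M. Suzuki. Anchoring for truthfulness: the Random-Anchor Volume mechanism for multi-facility location. arXiv:2608.16550, 2026.

[2] H. Chan, A. Filos-Ratsikas, B. Li, M. Li, C. Wang. Mechanism design for facility location problems: a survey. IJCAI 2021. arXiv:2106.03457.

[3] M. Charikar, C. Chekuri, T. Feder, R. Motwani. Incremental clustering and dynamic information retrieval. STOC 1997.

[4] B. Escoffier, L. Gourvès, K. T. Nguyen, F. Pascual, O. Spanjaard. Strategy-proof mechanisms for facility location games with many facilities. ADT 2011.

[5] D. Fotakis, C. Tzamos. Winner-imposing strategyproof mechanisms for multiple facility location games. WINE 2010.

[6] D. Fotakis, C. Tzamos. On the power of deterministic mechanisms for facility location games. *ACM Transactions on Economics and Computation*, 2014. arXiv:1207.0935.

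[7] D. Fotakis, C. Tzamos. Strategyproof facility location for concave cost functions. *Algorithmica* 76(1):143–167, 2016. arXiv:1305.3333.

[8] J. Jia. Product Gap mechanisms for multi-facility location. arXiv:2608.19633, 2026.

[9] W. A. Johnson, R. F. Mehl. Reaction kinetics in processes of nucleation and growth. *Transactions of the AIME* 135, 1939.

[10] P. Lu, X. Sun, Y. Wang, Z. A. Zhu. Asymptotically optimal strategy-proof mechanisms for two-facility games. EC 2010.

[11] M. Ma, B. Peng. Breaking the 4-approximation barrier in strategyproof two-facility location. arXiv:2608.09061, 2026.

[12] A. Meyerson. Online facility location. FOCS 2001.

[13] A. D. Procaccia, M. Tennenholtz. Approximate mechanism design without money. *ACM Transactions on Economics and Computation*, 2013.
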